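\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\oE}{\overline E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wind}{wind}

\title{\textbf{Complexes of Groups and Boundaries without Acylindricity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We build an $E\cZ$-structure for the fundamental group of a non-positively curved complex of groups from compatible structures on its local groups, under two local conditions. This removes the acylindricity and finite height hypotheses from Martin's combination theorem. We also show that the local conditions and compatibility cannot all be dropped: we construct a finite aspherical $2$-complex whose fundamental group has no $\cZ$-structure. This answers questions of Bestvina and of Farrell--Lafont in the negative.
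\end{abstract}

The $\cZ$-structures of Bestvina \cite{Bes} axiomatise the compactifications of hyperbolic and CAT(0) groups. Farrell and Lafont \cite{FL} introduced their equivariant version, the $E\cZ$-structures, and showed that a torsion-free group carrying one satisfies the Novikov conjecture. Bestvina asked whether every group with a finite classifying space has a $\cZ$-structure, and Farrell and Lafont asked the same for $E\cZ$-structures (see \cite{Gui,GHP}).

One way to produce such structures is to assemble them from those of the stabilisers of an action. Martin \cite[Theorem 0.1]{Mar} did this for non-positively curved complexes of groups with a compatible $E\cZ$-complex of spaces. He makes four assumptions: acylindricity of the action, the limit set property, the convergence property and the finite height property. Some non-acylindrical cases have been treated by other methods: direct products \cite{Tir}, Baumslag--Solitar groups \cite{GMT}, graphs of closed negatively curved or flat $n$-manifolds \cite{GMS}, and certain semidirect products with $\mathbb Z$ \cite{GHP}. In the last three cases the edge groups have finite index in the vertex groups.

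Our main result makes no assumption on the action beyond non-positive curvature. The terms are defined in Section 1.

\begin{thm}[Combination Theorem without Acylindricity]\label{main}
Let $G(\cY)$ be a non-positively curved complex of groups over a finite $M_\kappa$-simplicial complex $Y$, $\kappa\le 0$, with fundamental group $G$ and universal covering $X$. Suppose that it has a compatible $E\cZ$-complex of spaces satisfying
\begin{itemize}
\item[$(i)$] the convergence property,
\item[$(ii)$] the local convexity property. This follows from the limit set property, and is automatic if $Y$ is a graph.
\end{itemize}
Then $G$ admits an $E\cZ$-structure $(\oE,\partial G)$. For every simplex $\sigma$ of $X$, the inclusion of the fibre $E_\sigma$ extends to an equivariant embedding $\oE_\sigma\hookrightarrow\oE$, which sends $\partial G_\sigma$ onto the limit set of $G_\sigma$.
\end{thm}

\begin{cor}\label{hyp}
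The fundamental group of a finite non-positively curved simple complex of hyperbolic groups with quasiconvex local maps admits an $E\cZ$-structure. In particular, so does the fundamental group of any finite graph of hyperbolic groups with quasiconvex edge groups.
\end{cor}

One would like to go further and assume only that each local group has an $E\cZ$-structure. This is false, even for actions on trees.

\begin{thm}[A Group without a Boundary]\label{counter}
There is a finite aspherical $2$-complex whose fundamental group admits no $\cZ$-structure. Moreover, neither the class of groups with a $\cZ$-structure nor the class of groups with an $E\cZ$-structure is closed under HNN extensions over finitely generated free subgroups.
\end{thm}

We do not decide whether compatibility alone, without $(i)$ and $(ii)$, suffices in Theorem \ref{main}. Martin also shows that the convergence and finite height properties pass to $G$. This part of his theorem does need acylindricity, as the action of $\mathbb Z^2$ on a line shows. We do not treat his statement on intersections of limit sets in $\partial G$.

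The total space and the domains used below come from \cite{Mar}, which builds on Dahmani \cite{Dah}. The idea of compressing the fibres by a very slow function comes from \cite{Tir,GMT,GMS,GHP}. Here the compression makes the fibres look like trees, and we prove that the total space then looks like a CAT(0) space. Approximately CAT(0) metrics were used to build $\cZ$-structures in a different setting by Durham, Minsky and Sisto \cite{DMS}. The obstruction behind Theorem \ref{counter} rests on the familiar fact that functions on a $\cZ$-structure vary slowly at infinity, as in the Higson compactification \cite{Roe}. The example uses commuting stable letters in the manner of Higman \cite{Hig}, and its oscillating free subgroup was suggested by the work of Baker and Riley \cite{BR}.

Section 1 sets up complexes of spaces and their domains. Section 2 studies the directions in which a sequence can go to infinity over a bounded part of $X$. Section 3 constructs the approximately CAT(0) metrics, and Section 4 uses them to prove Theorem \ref{main}. Section 5 proves Theorem \ref{counter}.\\

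\noindent\textbf{Notations.} Simplices are closed. The \emph{carrier} $\sigma_y$ of a point $y$ is the smallest simplex containing it. We write $\mathrm{st}(\sigma)$ for the open star of $\sigma$, $b_\sigma$ for its barycentre, and $d$ for the metric of $X$. We fix a non-principal ultrafilter $\omega$ on $\mathbb N$. In Sections 2 and 3, limits and the words ``almost all'' refer to $\omega$.

\section{Complexes of spaces and their domains.}

\subsection{$E\cZ$-complexes of spaces.}

\begin{definition}
A \emph{$\cZ$-structure} for a group $G$ is a compact metrisable absolute retract $\oE$ with a closed subset $Z$ such that:
\begin{itemize}
\item $Z$ is a \emph{$\cZ$-set}: some homotopy $H_t$ of $\oE$ has $H_0=\mathrm{id}$ and $H_t(\oE)\cap Z=\varnothing$ for $t>0$;
\item $G$ acts properly and cocompactly on $E=\oE\setminus Z$;
\item for every compact $K\subset E$, the diameter of $gK$ in $\oE$ tends to $0$ as $g\to\infty$.
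\end{itemize}
It is an \emph{$E\cZ$-structure} if the action extends to $\oE$. As in \cite{Mar}, we then also require that $\oE$ be finite-dimensional and that $E$ be a CW model of the classifying space for proper actions.
\end{definition}

The complex $X$ is countable, complete and CAT(0), and $G$ acts on it cocompactly and without inversion. Lifted to $X$, a \emph{compatible $E\cZ$-complex of spaces} \cite[Definition 2.2]{Mar} consists of an $E\cZ$-structure $(\oE_\sigma,\partial G_\sigma)$ for the stabiliser of each simplex $\sigma$, together with embeddings $\oE_\tau\hookrightarrow\oE_\sigma$ for $\sigma\subset\tau$. These embeddings respect interiors, boundaries and composition, and $G$ acts on the whole system. We treat them as inclusions.

Gluing the products $\sigma\times E_\sigma$ gives a space $E$ with an equivariant projection $p:E\to X$. By \cite[Theorem 2.4]{Mar} and its proof, $E$ is a cocompact classifying space for proper actions of $G$, and a compact subset of $E_\sigma$ meets only finitely many $E_\tau$ with $\tau\supset\sigma$.

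\begin{definition}
The \emph{convergence property} holds if, for every $\sigma$ and $\eps>0$, only finitely many $\oE_\tau$ with $\tau\supset\sigma$ have diameter greater than $\eps$ in $\oE_\sigma$.

The \emph{local convexity property} holds if, for every $\sigma$ and $\xi\in\partial G_\sigma$, the union of the simplices $\tau\supset\sigma$ with $\xi\in\partial G_\tau$ meets all sufficiently small balls about each interior point of $\sigma$ in convex sets.
\end{definition}

The first condition restates condition $(iii)$ of \cite[Theorem 0.1]{Mar}. The second is clear when $X$ is a tree. Martin's \emph{limit set property} implies that, for $\tau,\tau'\supset\sigma$, limit sets in $\partial G_\sigma$ satisfy $\partial G_\tau=\Lambda G_\tau$ and $\Lambda G_\tau\cap\Lambda G_{\tau'}=\Lambda(G_\tau\cap G_{\tau'})$.

\begin{lem}\label{limitset}
The limit set property implies the local convexity property.
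\end{lem}
\begin{proof}
Let $y,y'$ lie in a ball contained in $\mathrm{st}(\sigma)$, with carriers $\tau,\tau'$, and let $\xi\in\partial G_\tau\cap\partial G_{\tau'}$. Then $\xi\in\Lambda(G_\tau\cap G_{\tau'})$. This group fixes $[y,y']$ pointwise, so $\xi\in\Lambda G_{\sigma_u}=\partial G_{\sigma_u}$ for every $u\in[y,y']$.
\end{proof}

\begin{center}
\textit{Until the end of Section 4, the hypotheses of Theorem \ref{main} are in force.}
\end{center}

\subsection{Domains.}

Let $\partial_{Stab}G$ be the quotient of $\coprod_\sigma\partial G_\sigma$ by the equivalence relation generated by the inclusions. The \emph{domain} $D(\xi)$ of a class $\xi$ is the union of the simplices $\sigma$ such that $\xi$ has a representative in $\partial G_\sigma$.

\begin{lem}\label{domain}
Each map $\partial G_\sigma\to\partial_{Stab}G$ is injective, and domains are convex.
\end{lem}
\begin{proof}
Take one copy of $\sigma$ for each representative of $\xi$ in $\partial G_\sigma$, and glue these copies along faces according to the inclusions. The result is a connected $M_\kappa$-complex with finitely many shapes, so it is complete. By local convexity, its natural map to $X$ is locally an isometric embedding. Since $X$ is CAT(0), the map is an isometric embedding \cite[II.4.14]{BH}.
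\end{proof}

\subsection{Coordinates.}

Let $\mu_v$ be the barycentric coordinate of a vertex $v$. There is $L\ge1$ such that every $\mu_v$ is $L$-Lipschitz and
\begin{equation}\label{face}
d(y,\sigma)\le L\sum_{v\notin\sigma}\mu_v(y)\qquad\text{for every face $\sigma$ of $\sigma_y$.}
\end{equation}
Put $c=1/(2L(\dim X+1))$. A set of diameter at most $c$ lies in the open star of a vertex. A geodesic of bounded length is a concatenation of boundedly many segments lying in simplices \cite[I.7.28]{BH}.

Let $O_\sigma=p^{-1}(\mathrm{st}(\sigma))$, let $f_\sigma:O_\sigma\to E_\sigma$ be the fibre coordinate, and identify $F_\sigma=p^{-1}(b_\sigma)$ with $E_\sigma$. To \emph{slide} a point is to move it within a set $\sigma\times\{z\}$, $z\in E_\sigma$. Fix a compact set $Q\subset E$ such that the translates of its interior cover $E$ and each $\sigma\times\{z\}$ lies in a translate of $Q$. Fix $o\in Q$, and put $x_0=p(o)$ and $\rad(x)=d(x_0,p(x))$. We call $\rad(x)$ the \emph{radius} of $x$.

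Finally, choose metrics $\bar d_v$ on the countably many $\oE_v$ whose diameters tend to $0$. Two points $x,x'$ form an \emph{$\eps$-link} if, for some vertex $v$, both lie in $O_v$ and $\bar d_v(f_vx,f_vx')<\eps$.

\section{Directions and levels.}

\subsection{The direction of a sequence.}

Let $X_\omega$ be the ultralimit of $(X,d,x_0)$. It is a complete CAT(0) space containing $X$ as a closed convex subset. It is the union of the ultralimits of bounded sequences of simplices, which we call its simplices. Barycentric coordinates, and the facts about them listed above, pass to the limit. In particular, the carriers of points near $y$ contain $\sigma_y$. A simplex of $X_\omega$ is \emph{old} if it lies in $X$, and \emph{new} otherwise. A simplex is old exactly when all its vertices are.

Let $\sigma=(\sigma_j)$ be a new simplex with an old vertex $w$. By the convergence property and local finiteness, the sets $\oE_{\sigma_j}\subset\oE_w$ converge to a point of $\partial G_w$. Its class $\beta(\sigma)\in\partial_{Stab}G$ does not depend on $w$: for two old vertices, the limit can be computed in the fibre of the edge joining them. The next lemma plays the role of the crossing lemma of \cite{Mar}.

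\begin{lem}\label{beta}
There is a locally constant map $\beta:X_\omega\setminus X\to\partial_{Stab}G$ such that $\beta(y)=\beta(\sigma_y)$ whenever $\sigma_y$ has an old vertex.
\end{lem}
\begin{proof}
The carrier of a point within distance $c$ of $X$ has an old vertex. The class $\beta(\sigma_y)$ is locally constant where it is defined, because enlarging the $\sigma_j$ shrinks the sets $\oE_{\sigma_j}$. For $y\notin X$, let $y^*$ be the point at distance $\min(c/2,d(y,X))$ from $X$ on the geodesic from $y$ to its projection on $X$. Put $\beta(y)=\beta(\sigma_{y^*})$. This is locally constant since $y^*$ depends continuously on $y$. If $\sigma_y$ has an old vertex, move $y$ towards it inside the interior of $\sigma_y$ to see that $\beta(y)=\beta(\sigma_y)$.
\end{proof}

A sequence $(x_j)$ in $E$ is \emph{escaping} if it has bounded radius and almost all its terms lie outside any given compact set. Choose vertices $v_j$ with $x_j\in O_{v_j}$, and let $v=(v_j)$. If $v$ is new, the sequence is escaping, and its \emph{direction} is defined to be $\beta(v)$. If $v$ is old, the sequence is escaping exactly when $\lim f_v(x_j)\in\partial G_v$, and its direction is then the class of this limit.

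The direction does not depend on the choice of $v$. Indeed, two choices span an edge. If both are new, this edge avoids $X$. If both are old, the limit can be computed in the fibre of the edge. If exactly one is old, both definitions give the value of $\beta$ on the edge. Directions are $G$-equivariant.

\begin{lem}[direction lemma]\label{dir}
Let $(x_j)$ be escaping, with direction $\xi$.
\begin{itemize}
\item[$(a)$] If $x'_j$ is joined to $x_j$ by a bounded number of $\eps_j$-links with $\eps_j\to0$, then $(x'_j)$ is escaping with direction $\xi$.
\end{itemize}
Conversely, let $(x_j')$ be escaping with direction $\xi$.
\begin{itemize}
\item[$(b)$] If $x_j,x'_j\in O_{v_j}$, then $\bar d_{v_j}(f_{v_j}x_j,f_{v_j}x'_j)\to0$.
\item[$(c)$] If $u_j\in[px_j,px'_j]$, there is an escaping sequence $(z_j)$ with direction $\xi$ such that $d(pz_j,u_j)\to0$.
\item[$(d)$] If both sequences have radius at most $R$, then for every $\eps>0$ and almost all $j$, the points $x_j,x'_j$ are joined by at most $N(R)$ $\eps$-links. Here $N(R)=\lceil4R/c\rceil+1$.
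\end{itemize}
\end{lem}
\begin{proof}
For $(a)$, compute the directions using the vertices that define the links. Statement $(b)$ follows from Lemma \ref{domain} if $(v_j)$ is old, and from the choice of the metrics if it is new.

For $(c)$, let $y=\lim px_j$ and $y'=\lim px'_j$. Each of these points either lies in $D(\xi)$, or lies outside $X$ and has $\beta$-value $\xi$. The geodesic $[y,y']$ meets $X$ in a possibly empty closed segment $J$, and $\beta=\xi$ on $[y,y']\setminus J$. An endpoint of $J$ is either $y$, or $y'$, or a limit of points outside $X$ whose carriers contain its own. In each case it lies in $D(\xi)$. So $J\subset D(\xi)$ by convexity. If $u=\lim u_j$ lies in $J$, take points $z_j$ over $u$ tending to $\xi$. Otherwise take any points $z_j$ over $u_j$.

For $(d)$, apply $(c)$ to points at most $c/2$ apart along the geodesic, and apply $(b)$ to consecutive ones.
\end{proof}

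\subsection{Levels.}

We now make Lemma \ref{dir} quantitative. Exhaust $G$ by increasing finite symmetric sets $S_k$ whose elements move $x_0$ by at most $k$. Given compact sets $\varnothing=C_0\subset C_1\subset\cdots$ and numbers $\eps_k>0$, write $x\approx_kx'$ if $x,x'\notin C_k$ and these points are joined by at most $N(2k)$ $\eps_k$-links. By convention, $x\approx_0x'$ always holds.

Let $\cW_{v,k}$ be an open cover of $\oE_v$ by sets of diameter less than $\eps_k$, with multiplicity at most $1+\dim\oE_v$. We take it to have a single member when $\oE_v$ has diameter less than $\eps_k$.

\begin{prop}\label{levels}
One can choose $\eps_k\to0$, and sets $C_k$ whose interiors exhaust $E$, with $Q\subset C_1$, so that the following hold for every $k\ge1$. In \textup{(V1)--(V7)}, the given points have radius at most $k$.
\begin{itemize}
\item[\textup{(V1)}] If $x\approx_{k+1}x'\approx_{k+1}x''$, then $x\approx_kx''$.
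\item[\textup{(V2)}] If $x\approx_{k+1}x'$ and $u\in[px,px']$, there is $z\approx_kx$ with $d(pz,u)\le1/k$.
\item[\textup{(V3)}] If $x,x'\in C_k$ and $u\in[px,px']$, there is $z\in C_{k+1}$ with $d(pz,u)\le1/k$.
\item[\textup{(V4)}] If $x,x'$ lie in a common translate of $C_k$ and $x\notin C_{k+1}$, then $x\approx_kx'$.
\item[\textup{(V5)}] If $x\approx_{k+1}x'$ and $g\in S_k$, then $gx\approx_kgx'$.
\item[\textup{(V6)}] A map from a sphere to $F_\sigma$ with pairwise $\approx_{k+1}$-related values extends to a map from the disc to $F_\sigma$ with pairwise $\approx_k$-related values.
\item[\textup{(V7)}] A subset of $O_v$ with pairwise $\approx_{k+1}$-related points is sent by $f_v$ into a member of $\cW_{v,k}$.
\item[\textup{(V8)}] For each $\sigma$, either all points of $F_\sigma$ are pairwise $\approx_k$-related, or there is a continuous map $\theta_k:F_\sigma\to F_\sigma\cap C_{k+1}$ which fixes $F_\sigma\cap C_k$ pointwise and satisfies $\theta_kx\approx_kx$ for $x\notin C_k$.
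\item[\textup{(V9)}] $S_kC_k\subset C_{k+1}$.
\end{itemize}
\end{prop}
\begin{proof}
Suppose $C_k$ and $\eps_k$ have been chosen. Each property persists when $C_{k+1}$ is enlarged and $\eps_{k+1}$ is decreased, so we may treat them separately. Property (V9) is clear. So is (V3), since the union of the geodesics between points of $p(C_k)$ is compact.

For (V8), the first alternative holds if $\sigma$ has a vertex $v$ such that $O_v$ misses $C_k$ and $\oE_v$ has diameter less than $\eps_k$. This leaves finitely many $\sigma$. For each of these, let $H_t$ push $\oE_\sigma$ off $\partial G_\sigma$. Choose a continuous $\phi:\oE_\sigma\to[0,1]$ which vanishes near $F_\sigma\cap C_k$ and is positive on $\partial G_\sigma$. For small $t>0$, put $\theta_kx=H_{t\phi(x)}(x)$. Its image is relatively compact in $E_\sigma$, and we enlarge $C_{k+1}$ to contain it.

If one of the other properties failed for all choices, we would get a sequence of counterexamples with $\eps_{k+1}\to0$ and $C_{k+1}$ exhausting $E$. Sequences of $\approx_{k+1}$-related points in these counterexamples are escaping and have the same direction, by Lemma \ref{dir}$(a)$. On the other hand, escaping sequences of radius at most $2k$ with the same direction are almost always $\approx_k$-related, by $(d)$. This proves (V1) and (V5), and, together with $(c)$, also (V2). Property (V7) concerns finitely many vertices, and follows from $(b)$ and the existence of Lebesgue numbers.

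For (V4), let $x_j,x'_j\in g_jC_k$, so that $g_j\to\infty$. Cover a connected compact set containing $C_k$ by finitely many open sets $U$, each relatively compact in some $O_v$. The $\bar d_{g_jv}$-diameter of $f_{g_jv}(g_jU)$ tends to $0$. This holds by the choice of the metrics if $(g_jv)$ is new, and by the definition of a $\cZ$-structure if it is old. So $(a)$ applies.

For (V6), let the spheres lie in $F_{\sigma_j}$. If $(\sigma_j)$ is new, all sequences in these fibres have the same direction, and any extension will do. If it is an old simplex $\sigma$, then by $(b)$ the spheres converge uniformly to a point of $\partial G_\sigma$. Since $\oE_\sigma$ is locally contractible and $\partial G_\sigma$ is a $\cZ$-set, they bound discs in $E_\sigma$ converging to that point.
\end{proof}

Define the \emph{level} of a point and the \emph{product} of two points by
\[
\rho(x)=\max\{k: x\notin C_k\},\qquad (x|x')=\max\{k:x\approx_kx'\}.
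\]
Thus $(x|x')\le\rho(x)=(x|x)$. By (V1), for points of radius at most $k$, the relation $x\approx_kx'$ is equivalent to $(x|x')\ge k$. The second alternative of (V8) holds whenever $F_\sigma$ meets $C_k$. Put $\rho_m=\max(m,\rho)$ and $(x|x')_m=\max(m,(x|x'))$.

\begin{cor}\label{tools}
There is a constant $A$ such that, for all large $m$ and for given points of radius at most $m/2$, the following hold.
\begin{itemize}
\item[$(1)$] $(x|x'')_m\ge\min\{(x|x')_m,(x'|x'')_m\}-1$.
\item[$(2)$] If $x,x'$ lie in a common translate of $C_m$, then $(x|x')_m\ge\rho_m(x)-1$. This applies in particular to sliding.
\item[$(3)$] For $u\in[px,px']$ there is a point $z$ with $d(pz,u)\le A/m$, $(z|x)_m\ge(x|x')_m-A$ and $\rho_m(z)\le\max\{\rho_m(x),\rho_m(x')\}+A$.
\item[$(4)$] A sphere in $O_\sigma$ on which $(\cdot|x)_m\ge k$ and $\rho_m\le K$ bounds a disc in $O_\sigma$ on which $(\cdot|x)_m\ge k-A$ and $\rho_m\le K+A$.
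\end{itemize}
\end{cor}
\begin{proof}
Statements (1) and (2) are (V1) and (V4). We use them below without mention.

For (3), let $K=\max\{\rho_m(x),\rho_m(x')\}$. By (V3) there is $z'$ of level at most $K+1$ with $d(pz',u)\le1/m$. If $(x|x')\le m+1$, take $z=z'$. Otherwise (V2) gives $z''$ with $d(pz'',u)\le 1/m$ and $(z''|x)\ge(x|x')-1$. By \eqref{face}, the carriers of $pz'$ and $pz''$ have a common face $\sigma$ within $O(1/m)$ of $u$. Slide both points into $F_\sigma$, which therefore meets $C_{K+3}$. Apply $\theta_{K+3}$ to $z''$, and slide the result to a point over $\sigma$ near $u$.

For (4), slide the sphere into $F_\sigma$. Fill it there using (V6) if $k\ge m+4$, and using contractibility of $F_\sigma$ otherwise. Then apply $\theta_{K+2}$ to the filling.
\end{proof}

\section{The geometry of the total space.}

\subsection{Gauges.}

A \emph{gauge} is a non-decreasing unbounded function $h:\mathbb N\to[0,\infty)$ with $h(1)=0$. Let $m(h)$ be its largest zero. Its \emph{mesh} $\eps(h)$ is the maximum of $1/m(h)$ and $\sup_k(h(k+1)-h(k))$. We call $h(\rho(x))$ the \emph{height} of $x$, and put
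\begin{gather*}
\nu_h(x,x')=h(\rho(x))+h(\rho(x'))-2h((x|x')),\\
a_h(x,x')=d(px,px')+\nu_h(x,x'),\qquad |x|_h=a_h(o,x)=\rad(x)+h(\rho(x)).
\end{gather*}
We only consider gauges of small mesh, and apply Corollary \ref{tools} with $m=m(h)$. By part (1), $\nu_h+2\eps(h)$ satisfies the triangle inequality on points of radius at most $m(h)/2$.

A \emph{step} is a pair of points $x,x'$ in a common $\sigma\times E_\sigma$. Its cost is
\[
\big(d(px,px')^2+(\nu_h(x,x')+2\eps(h))^2\big)^{1/2}.
\]
Let $d_h(x,x')$ be the infimal total cost of a sequence of steps from $x$ to $x'$. This is a pseudo-metric on $E$.

Fix gauges $h_j$ whose mesh tends to $0$. Call a sequence $(x_j)$ \emph{moderate} if $\lim|x_j|_{h_j}<\infty$. Our goal is the following.

\begin{prop}\label{cat0}
The ultralimit of $(E,d_{h_j},o)$ is a complete CAT(0) space on which $G$ acts by isometries. Its points are represented by the moderate sequences. For two such sequences, with $h'_j=\max(h_j-1,0)$,
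\[
\tfrac12\lim a_{h_j}\le\lim d_{h_j}\le\lim a_{h_j},\qquad
\lim d_{h'_j}\le\lim d_{h_j}\le\lim d_{h'_j}+2.
\]
\end{prop}

\subsection{A model for the limit.}

By Corollary \ref{tools}(1), $\lim\nu_{h_j}$ is a $0$-hyperbolic pseudo-metric on moderate sequences. The associated metric space therefore embeds in an $\mathbb R$-tree $(T,d_T)$, which we root at the class of $o$. Let $M\subset X_\omega\times T$ be the set of pairs $(\lim px_j,[x_j])$ with $(x_j)$ moderate. We give $X_\omega\times T$ the $\ell^2$ product metric. Put
\[
T_\sigma=\{\zeta:\sigma\times\{\zeta\}\subset M\},\qquad D_\zeta=\{y:(y,\zeta)\in M\}.
\]

\begin{lem}\label{slices}
We have $M=\bigcup_\sigma\sigma\times T_\sigma$. Each $T_\sigma$ is convex, each $D_\zeta$ is a closed convex subcomplex, and the projection of $M$ to $X_\omega$ is convex.
\end{lem}
\begin{proof}
By Corollary \ref{tools}(2), sliding does not change the class of a sequence in $T$. So $(y,\zeta)\in M$ implies $\zeta\in T_{\sigma_y}$. This proves the first claim and shows that $D_\zeta$ is a closed subcomplex. The convexity of $D_\zeta$ and of the projection follow from Corollary \ref{tools}(3).

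Let $\zeta,\zeta'\in T_\sigma$ be represented by $x_j,x'_j\in F_{\sigma_j}$, and let $\lim h_j((x_j|x'_j))\le t<\lim h_j(\rho(x_j))$. Choose $k_j>(x_j|x'_j)$ with $h_j(k_j)\to t$. The second alternative of (V8) holds for $k_j$, and $\theta_{k_j}x_j$ represents the point at height $t$ between the root and $\zeta$. By symmetry, $[\zeta,\zeta']\subset T_\sigma$.
\end{proof}

A \emph{chain} in $M$ is a finite concatenation of product geodesics, each with both endpoints in some $\sigma\times T_\sigma$. By Lemma \ref{slices}, chains lie in $M$. For a segment $I\subset T$, put $D_I=\bigcap_{\zeta\in I}D_\zeta$. Every geodesic of $D_I\times I$ is a chain. Let $d_M$ be the infimal length of a chain between two points.

\begin{lem}\label{ell1}
We have $d_M((y,\zeta),(y',\zeta'))\le d(y,y')+d_T(\zeta,\zeta')$.
\end{lem}
\begin{proof}
The geodesic $[y,y']$ runs through finitely many open simplices, and $T_\sigma\ne\varnothing$ for each of them. So there is a chain between the two points which moves alternately along $[y,y']$, monotonically, and in $T$. Its projection to $T$ is an edge path in a finite tree. If this path visits a vertex $\zeta''$ twice, replace the intervening part by a geodesic in $D_{\zeta''}\times\{\zeta''\}$. After finitely many replacements, both projections are monotone along geodesics.
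\end{proof}

\begin{lem}[path lemma]\label{path}
If $\gamma:[0,\ell]\to M$ is $1$-Lipschitz for the product metric, then $d_M(\gamma(0),\gamma(\ell))\le\ell$.
\end{lem}
\begin{proof}
For $0<\lambda\le c$, let $e_\lambda(y)$ be the sum of those coordinates $\mu_v(y)$ that are at most $L\lambda$. Let $(y,\zeta),(y',\zeta')\in M$ be at product distance at most $\lambda$. Then $\sigma=\sigma_y\cap\sigma_{y'}$ is nonempty. By \eqref{face}, $y$ and $y'$ are within $Le_\lambda(y)$ and $Le_\lambda(y')$ of $\sigma$. Moving to $\sigma$, crossing $\sigma\times T_\sigma$ and moving back gives
\[
d_M((y,\zeta),(y',\zeta'))\le\lambda+2L(e_\lambda(y)+e_\lambda(y')).
\]
Write $\gamma(t)=(y(t),\zeta(t))$. Apply this bound to the subdivision of $[0,\ell]$ by the points of $t_0+\lambda\mathbb Z$, and average over $t_0\in[0,\lambda)$. We obtain
\[
d_M(\gamma(0),\gamma(\ell))\le\ell+O(\lambda)+4L\int_0^\ell\frac{e_\lambda(y(t))}{\lambda}\,dt.
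\]
The integrand is at most $L(\dim X+1)$, and for each $t$ it vanishes once $\lambda$ is small. The result follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of \ref{cat0}]
\textit{The limit is $(M,d_M)$.} Two sequences representing the same point $(y,\zeta)$ can be slid into the same fibres, over points of the simplices that converge to $\sigma_y$. They are therefore joined by three steps of cost tending to $0$. It follows that every chain in $M$ can be approximated by sequences of steps, and so $\lim d_{h_j}\le d_M$ on moderate sequences.

Conversely, take sequences of steps starting at a moderate sequence, with total cost tending to $\ell<\infty$. By the triangle inequality, all their points are moderate. Parametrise them proportionally to cost by $[0,\ell]$. The steps in progress at time $t$ converge to a product geodesic in $M$. Let $\gamma(t)$ be the point dividing it in the limiting ratio. The triangle inequality for $\nu_h+2\eps(h)$ and Minkowski's inequality show that $\gamma$ is $1$-Lipschitz for the product metric. Lemma \ref{path} then bounds the $d_M$-distance between its endpoints by $\ell$.

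So the ultralimit is $(M,d_M)$, which is therefore complete. The first pair of inequalities follows from Lemma \ref{ell1}, as $d_M$ dominates the product metric.

\textit{Curvature.} Join four points of $M$ pairwise by almost minimal chains. Their projections cover a finite subtree of $T$, which we subdivide at the projections of all breakpoints. Glue the spaces $D_\zeta$, for the vertices $\zeta$ of this tree, and the spaces $D_I\times I$, for its edges $I$, along the complete convex sets $D_I\times\{\zeta\}$. By the gluing theorem \cite[II.11.1]{BH}, the result is CAT(0). It contains the six chains, and its geodesics are chains in $M$. So it reproduces the six distances as accurately as we wish. Since $d_M$ has approximate midpoints and is complete, it is CAT(0) by \cite[II.3.9]{BH}.

\textit{The action.} By (V5), a fixed $g\in G$ changes $(x|x')_m$ by at most $1$ when $m$ is large. So $g$ preserves $\lim\nu_{h_j}$, the set $M$, and the lengths of chains.

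\textit{Change of gauge.} Passing to $h'_j$ collapses the unit ball about the root of $T$ and replaces $M$ by its image $M'$. Hence $d_{M'}\le d_M$. Conversely, consider a chain in $M'$. Its parts before the first and after the last visit to the root lift to chains in $M$ of the same length. By Lemma \ref{ell1}, the two lifts can be joined at a cost exceeding the length of the middle part by at most $2$.
\end{proof}

\subsection{Estimates for a fixed gauge.}

For $t\ge0$, put $q_tx=x$ if $d_h(o,x)\le t$. Otherwise let $q_tx$ be a point $z$ minimising, up to $\eps(h)$, the quantity
\[
|d_h(o,z)-t|+|d_h(z,x)-d_h(o,x)+t|.
\]
In the limit, $q_t$ becomes the radial retraction onto a ball of $M$. Enumerate the simplices of $X$.

\begin{cor}\label{estimates}
Let $R\ge1$ be an integer and let the mesh of $h$ be small enough in terms of $R$. The following hold up to an additive error $1/R$, for $0\le t\le t'\le R$ and for points satisfying $|\cdot|_h\le R$ or $d_h(o,\cdot)\le R$.
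\begin{itemize}
\item[\textup{(Q1)}] $a_h/2\le d_h\le a_h$, and $d_{h'}\le d_h\le d_{h'}+2$ for $h'=\max(h-1,0)$.
\item[\textup{(Q2)}] $d_h(x,x')\le d(px,px')$ if $x,x'$ lie in a common translate of $C_R$.
\item[\textup{(Q3)}] $d_h(o,q_tx)=\min(t,d_h(o,x))$ and $d_h(x,q_tx)=d_h(o,x)-d_h(o,q_tx)$. Also $d_h(q_tx,q_{t'}x)\le t'-t$ and $d_h(q_tq_{t'}x,q_tx)=0$.
\item[\textup{(Q4)}] $d_h(q_tx,q_tx')\le d_h(x,x')$. If $1\le t\le d_h(o,x)$, this bound can be multiplied by $2t/d_h(o,x)$.
\item[\textup{(Q5)}] For $g\in S_R$, we have $d_h(gx,gx')=d_h(x,x')$ and $d_h(gq_tx,q_tgx)\le2d(x_0,gx_0)$.
\item[\textup{(Q6)}] If $\sigma$ is among the first $R$ simplices, $x\in F_\sigma$, $k\ge m(h)$ and $h(k)\le R$, then $d_h(q_{h(k)}x,\theta_kx)\le2d(x_0,b_\sigma)$.
\end{itemize}
\end{cor}
\begin{proof}
A sequence of counterexamples with mesh tending to $0$ would violate the corresponding exact statement in $M$. For (Q1) and (Q2), these statements are Proposition \ref{cat0} and Corollary \ref{tools}(2). For (Q3) and (Q4), they are standard properties of radial retractions in a CAT(0) space.

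For (Q5) and (Q6), note that radial retractions of the same radius about two centres at distance $r$ differ by at most $2r$, by convexity of the metric. Take as second centre $go$, respectively the point of $M$ over $b_\sigma$ and the root. In the latter case, the geodesic to $x$ lies in $\{b_\sigma\}\times T_\sigma$, and $\theta_k$ becomes the retraction along it.
\end{proof}

\begin{lem}[filling lemma]\label{fill}
There is a constant $A_1$ with the following property. For every $R$, if the mesh of $h$ is small enough, then every sphere of dimension at most $\dim E$ in $\{|\cdot|_h\le R\}$ with $a_h$-diameter $s$ bounds a disc of $a_h$-diameter at most $8s+A_1$.
\end{lem}
\begin{proof}
Let $\alpha$ be the sphere, $x$ one of its values, and $m=m(h)$. Let $k$ be the minimum of $(\cdot|x)_m$ on $\alpha$, and $K$ the maximum of $\rho_m$. Extend $p\alpha$ to a map $\bar\alpha$ of the disc by coning along geodesics to $px$.

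Triangulate the disc finely. For each simplex $\Delta$, the vertices $v$ with $\mu_v>1/(2\dim X+2)$ throughout $\bar\alpha(\Delta)$ then span a nonempty simplex $\sigma_\Delta$. If $\Delta'\subset\Delta$, then $O_{\sigma_{\Delta'}}\subset O_{\sigma_\Delta}$. Extend $\alpha$ skeleton by skeleton so that $\Delta$ maps into $O_{\sigma_\Delta}$, using Corollary \ref{tools}(3) at interior vertices and (4) on higher simplices.

On the resulting disc, $(\cdot|x)_m\ge k-A'$ and $\rho_m\le K+A'$, where $A'=A(\dim E+2)$. Hence $\nu_h(\cdot,x)\le3s+3$ when $A'\eps(h)\le1$. The projection of the disc lies within a bounded distance of the ball of radius $s$ about $px$.
\end{proof}

\begin{lem}[covering lemma]\label{cover}
There are constants $\lambda>0$ and $A_2$ with the following property. For every $R$, if the mesh of $h$ is small enough, then $\{|\cdot|_h\le R\}$ has a cover of multiplicity at most $A_2$ by sets of $a_h$-diameter at most $A_2$, such that every subset of $a_h$-diameter at most $\lambda$ lies in one member.
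\end{lem}
\begin{proof}
For an integer $i\ge3$, let $k_i\ge m(h)$ be the largest integer with $h(k_i)\le i-2$. For each vertex $v$, integer $i\geq0$ and $W\in\cW_{v,k_i}$, take the set
\[
\{x\in O_v:\ |x|_h\le R,\ |h(\rho(x))-i|<1,\ f_vx\in W\},
\]
omitting the last condition when $i\le2$. The multiplicity is at most $2(\dim X+1)(1+\max_v\dim\oE_v)$. For $i\ge3$, two points of such a set satisfy $(x|x')\ge k_i$. So $\nu_h\le7$ on each set, and the diameters are bounded.

A set of $a_h$-diameter at most $\lambda=\min(c,1/4)$ lies in some $O_v$, and its heights lie in some interval $(i-1,i+1)$. If $i\ge3$, its points have pairwise products greater than $k_i$, and (V7) provides $W$.
\end{proof}

\section{The boundary of $G$.}

\subsection{A sequence of retractions.}

Put $r_n=(n+1000)!$ and $\eta_n=10r_n/r_{n+1}$, so that $\eta_n\le1/100$ and $\eta_n\to0$. Choose a gauge $h$ growing so slowly that, for every $n$, the gauge $h_n=\max(h-n,0)$ satisfies \ref{estimates}, \ref{fill} and \ref{cover} with $R=10r_n$. Write $a_n$, $d_n$ and $q^n_t$ for the objects associated with $h_n$, and put $|x|=|x|_h$. Sublevel sets of $|\cdot|$ are relatively compact, and
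\[
0\le a_n-a_{n+1}\le2,\qquad |x|-n\le a_n(o,x)\le|x|.
\]

Let $\pi_n=q^{n+1}_{r_n}$. It fixes every $x$ with $|x|\le r_n-1$. So $c_nx=\pi_n\pi_{n+1}\cdots\pi_Nx$ does not depend on $N$ when $N$ is large. By (Q1), (Q3) and downward induction,
\begin{equation}\label{size}
\min(|x|,r_n-2)\le|c_nx|\le3r_n.
\end{equation}
Consider the pseudo-metrics $\delta_n(x,x')=d_{n+1}(c_nx,c_nx')$. By (Q1), (Q4) and \eqref{size},
\begin{equation}\label{contract}
\delta_n\le\delta_{n+1}+4,\qquad\text{and}\qquad
\delta_n(x,x')\le\eta_n(\delta_{n+1}(x,x')+4)\ \text{ if }|x|\ge r_{n+1}.
\end{equation}
Iterating these inequalities gives the following.
\begin{itemize}
\item[$(*)$] If $|x|\ge r_{l-3}$ and $\delta_l(x,x')\le s$, then $\delta_n(x,x')\le s+12$ for all $n\le l$. Moreover $\delta_n(x,x')\le1$ once $l-n$ is large enough in terms of $s$.
\end{itemize}
Define
\[
W_n=\{(x,x'):\ |x|,|x'|\ge r_{n+1},\ \delta_n(x,x')\le1\}.
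\]
By \eqref{contract}, we have $W_{n+1}\circ W_{n+1}\circ W_{n+1}\subset W_n$.

Let $n(x)$ be the least $n$ with $|x|\le r_n$. Call a set \emph{$s$-small} if $a_{n(x)}(x,x')\le s$ for any two of its points. Below, ``far enough'' refers to $|\cdot|$. On an $s$-small set that is far enough, $n(\cdot)$ varies by at most $1$. At the cost of changing $s$, smallness may therefore be tested with $a_l$ or $d_l$, for any $l$ within a fixed distance of $n(x)$ such that $|x|\le9r_l$.

\begin{lem}\label{small}
\begin{itemize}
\item[$(a)$] For every compact set $K$, there is $s$ such that all but finitely many translates of $K$ are $s$-small.
\item[$(b)$] An $s$-small pair $\{x,x'\}$ that is far enough satisfies $\delta_l(x,x')\le s+13$ for $l\le n(x)+2$. It lies in $W_n$ if it is far enough in terms of $s$ and $n$.
\item[$(c)$] For every $s$, there is $s'$ such that every $s$-small sphere of dimension at most $\dim E$ that is far enough bounds an $s'$-small disc.
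\end{itemize}
\end{lem}
\begin{proof}
Part $(a)$ follows from (Q1) and (Q2), and $(c)$ from Lemma \ref{fill}. For $(b)$, note that $c_l$ fixes both points when $l=n(x)+2$, and apply $(*)$.
\end{proof}

\subsection{The compactification.}

By the metrisation lemma for uniform spaces, the unions of the $W_n$ with the diagonal form a basis for the uniformity of a bounded metric $\delta$ on the set $E$. Let $\partial G$ be the set of points added by completing $(E,\delta)$. The image of $c_n$ is relatively compact. By (Q2), the set $\{|\cdot|\ge r_{n+1}\}$ is therefore a finite union of sets with pairwise $W_n$-related points. Hence $\partial G$ is compact, and every sequence leaving all compact subsets of $E$ has a subsequence $\delta$-converging to a point of $\partial G$.

By Lemma \ref{small}, the $\delta$-diameter of $gK$ tends to $0$ for every compact $K$. Using a partition of unity, we can thus make each function $\delta(\cdot,z)$, $z\in\partial G$, continuous on $E$ by adding a function that vanishes at infinity. Do this for a countable dense set of points $z$. Let $\oE$ be the closure of the graph of the resulting map $E\to\mathbb R^{\mathbb N}$ in $E^+\times\mathbb R^{\mathbb N}$, where $E^+$ is the one-point compactification.

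Then $\oE=E\sqcup\partial G$ is compact and metrisable, and $E$ is a dense open subspace. Convergence to a point of $\partial G$ is the same as $\delta$-convergence. In particular, the translates of a compact set have diameters tending to $0$ in $\oE$.

\begin{lem}\label{action}
The action of $G$ extends continuously to $\oE$.
\end{lem}
\begin{proof}
Fix $g\in G$. By (V9), the difference $|gx|-|x|$ is bounded. For $x$ far enough, put $e_n=d_{n+1}(gc_nx,c_ngx)$. This vanishes for $n\ge n(x)+2$. For $n$ large in terms of $g$, properties (Q1), (Q4) and (Q5) give
\[
e_n\le2d(x_0,gx_0)+1+\eta(e_{n+1}+4),
\]
where $\eta=\eta_n$ if $|gx|\ge r_{n+1}$, and $\eta=1$ otherwise. The second case occurs for at most four values of $n<n(x)+2$. So $e_n\le B$ for all large $n$, where $B$ depends only on $g$.

If $(x,x')\in W_{n+1}$, it follows that $\delta_{n+1}(gx,gx')\le2B+2$. For large $n$, \eqref{contract} then gives $(gx,gx')\in W_n$. So $g$ is uniformly continuous for $\delta$.
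\end{proof}

\begin{lem}\label{dim}
The space $\oE$ is finite-dimensional.
\end{lem}
\begin{proof}
Take the cover of Lemma \ref{cover} for $h_{n+1}$. For each member $U$, let $\widehat U$ be the set of $z\in\partial G$ having a neighbourhood $V$ with $c_n(V\cap E)\subset U$. The sets $\widehat U$ are open and have multiplicity at most $A_2$.

Every $z\in\partial G$ has a neighbourhood whose points in $E$ are pairwise $W_{n+1}$-related, so that $\delta_n\le5\eta_n$ on it. For large $n$, the sets $\widehat U$ therefore cover $\partial G$, by (Q1). Two points of $E$ close to $\widehat U$ satisfy $\delta_n\le A_2+1$, so they are $W_{n-1}$-related when $n$ is large. Thus these covers become arbitrarily fine, and $\dim\partial G<A_2$. As $E$ is finite-dimensional, so is $\oE$, by the countable sum theorem.
\end{proof}

\subsection{The $\cZ$-set property.}

\begin{prop}\label{zset}
Every neighbourhood $U$ of a point $z\in\partial G$ contains a neighbourhood $V$ of $z$ such that every sphere of dimension at most $\dim E$ in $V\cap E$ bounds a disc in $U\cap E$.
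\end{prop}
\begin{proof}
Choose $n$ such that every point $(W_n\circ W_n)$-related to a point near $z$ lies in $U$. Let $m$ be large in terms of $n$, and let $V$ be so small that the points of $V\cap E$ are pairwise $W_m$-related. Let $\alpha:S^i\to V\cap E$. Triangulate $S^i$ so that the image of each simplex lies in a translate of $Q$.

For $l\ge m$ and integers $r_l\le t\le4r_{l+1}$, consider the maps $q^{l+1}_tc_{l+1}$. For fixed $l$, they run from $c_l$ to $c_{l+1}$. Concatenating them gives a finite sequence of maps $c^0=c_m,c^1,\dots,c^J$, the last of which fixes the image of $\alpha$ pointwise. Write $c^\tau=q_t^{l+1}c_{l+1}$.

\medskip
\noindent\textit{Claim 1: There is $s$, independent of $m$ and $\alpha$, such that if $x,x'$ lie in the image of one simplex, then $\{c^\tau x,c^{\tau+1}x,c^\tau x',c^{\tau+1}x'\}$ is $s$-small.}

If $l\ge n(x)+2$, this set is $\{x,x'\}$, and Lemma \ref{small}$(a)$ applies. Otherwise $\delta_{l+1}(x,x')$ is bounded, by Lemma \ref{small}$(b)$. The four points then have bounded $d_{l+1}$-diameter, by (Q1), (Q3) and (Q4). Since $r_{l-2}-2\le|\cdot|\le7r_{l+1}$ on them, they form a small set.

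\medskip
\noindent\textit{Claim 2: For $x$ in the image of $\alpha$, the point $y=c^\tau x$ is $W_{m-2}$-related to $x$.}

We may assume that $l\le n(x)+1$, as otherwise $y=x$. We have $d_{l+2}(o,c_{l+1}x)\le r_{l+1}+1$. Applying (Q1), (Q3) and (Q1) again gives $d_{l+2}(o,y)\le r_{l+1}+6$. Hence $c_{l+1}y=\pi_{l+1}y$ is within $d_{l+1}$-distance $10$ of $y$. By (Q3), $\pi_ly$ is within $1$ of $c_lx$. So $\delta_l(x,y)\le12$. Now $(*)$ gives $\delta_{m-1}(x,y)\le24$, and \eqref{contract} gives $\delta_{m-2}(x,y)\le1$. As $|y|\ge r_m-2$, the claim follows.

\medskip
Regard the disc as $S^i\times[0,J]$ with a cell attached along $S^i\times\{0\}$. Map $S^i\times\{J\}$ by $\alpha$, and send each other vertex $(w,\tau)$ to $c^\tau\alpha(w)$. The vertices of each product cell have small image by Claim 1. So do the vertices of the attached cell, since $\delta_m\le1$ on $V\cap E$.

Extend the map skeleton by skeleton using Lemma \ref{small}$(c)$. The image of every cell is then $s'$-small, with $s'$ independent of $m$ and $\alpha$. For large $m$, every point of the disc is thus $W_n$-related to some $c^\tau\alpha(w)$. By Claim 2, the disc lies in $U$.
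\end{proof}

\subsection{Proof of the main theorem.}

\begin{lem}\label{embed}
The inclusion $F_\sigma\subset E$ extends to a $G_\sigma$-equivariant embedding $\oE_\sigma\hookrightarrow\oE$.
\end{lem}
\begin{proof}
Let $k_n$ be the least integer with $h_{n+1}(k_n)\ge r_n$. For $x\in F_\sigma$ and large $n$, the point $\theta_{k_n}\theta_{k_{n+1}}x$ is within $d_{n+1}$-distance $1$ of $\theta_{k_n}x$, by Corollary \ref{tools}(1) and (Q1). The recursion in the proof of Lemma \ref{action}, with (Q6) in place of (Q5), then bounds $d_{n+1}(c_nx,\theta_{k_n}x)$ by a constant depending only on $\sigma$.

Let $(x_j)$ and $(x'_j)$ converge to points of $\partial G_\sigma$ in $\oE_\sigma$. If the limits agree, then $(x_j|x'_j)\to\infty$. Hence $\limsup_j\delta_n(x_j,x'_j)$ is bounded independently of $n$, and $\delta(x_j,x'_j)\to0$ by \eqref{contract}. If the limits differ, then $(x_j|x'_j)$ is bounded, by (V7). For large $n$, the points $\theta_{k_n}x_j$ and $\theta_{k_n}x'_j$ are then at $a_{n+1}$-distance at least $r_n$, so $(x_j,x'_j)\notin W_n$ for large $j$. The inclusion therefore extends continuously and injectively to the compact space $\oE_\sigma$.
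\end{proof}

\begin{proof}[Proof of \ref{main}]
We use the criterion of Bestvina and Mess \cite{BM}, in the form stated in \cite[Lemma 5.3]{Mar}. Let $\oE$ be a finite-dimensional metrisable compact space and $Z$ a closed nowhere dense subset with contractible and locally contractible complement. Suppose that every neighbourhood $U$ of a point of $Z$ contains a neighbourhood $V$ such that $V\setminus Z\to U\setminus Z$ is null-homotopic. Then $\oE$ is a Euclidean retract and $Z$ is a $\cZ$-set.

An open subset of $E$ is dominated by a polyhedron of dimension at most $\dim E$. So finitely many successive applications of Proposition \ref{zset} give the required $V$. Together with Lemmas \ref{action} and \ref{dim} and the construction of $\oE$, this shows that $(\oE,\partial G)$ is an $E\cZ$-structure. The last assertion is Lemma \ref{embed}, since $G_\sigma$ acts cocompactly on $F_\sigma$.
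\end{proof}

\begin{proof}[Proof of \ref{hyp}]
In \cite[Section 6.2]{Mar}, Rips complexes of the local groups are shown to form a compatible $E\cZ$-complex of spaces with the limit set and convergence properties. That argument uses neither acylindricity nor hyperbolicity of $X$. Apply Lemma \ref{limitset} and Theorem \ref{main}. After subdivision, a graph of groups is a non-positively curved simple complex of groups.
\end{proof}

\section{A group with no $\cZ$-structure.}

The notation of the previous sections is no longer in force.

\subsection{Winding numbers.}

Let $Y$ be a finite aspherical $2$-complex with universal cover $\widetilde Y$, and fix an oriented $2$-cell $\square$ of $\widetilde Y$. Every edge loop $\alpha$ in $\widetilde Y$ bounds a unique cellular $2$-chain. Let $\wind(\alpha)$ be the coefficient of $\square$ in this chain.

\begin{lem}[winding lemma]\label{winding}
Suppose that $\pi_1Y$ admits a $\cZ$-structure. Let $\alpha_N$ be edge loops of length $O(N)$ that cross each edge a uniformly bounded number of times. Then $\wind(\alpha_N)=o(N)$.
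\end{lem}
\begin{proof}
The boundary swapping theorem \cite[Theorem 1.3]{GM} states that if a group has a $\cZ$-structure, then every proper metric absolute retract on which it acts geometrically can be compactified to one. So we may assume that the $\cZ$-structure is a compactification $\overline Y$ of $\widetilde Y$.

Let $y$ be the centre of $\square$. The isomorphism $H_1(\widetilde Y\setminus y)\cong H_2(\widetilde Y,\widetilde Y\setminus y)\cong\mathbb Z$ is induced by a map $\phi:\widetilde Y\setminus y\to\mathbb R/\mathbb Z$, whose degree on an edge loop $\alpha$ is $\wind(\alpha)$. Let $H_t$ push $\overline Y$ off its boundary. For small times, this homotopy keeps the compact set $\overline Y\setminus\mathrm{int}(\square)$ away from $y$. So for small $t>0$, the map $\phi H_t$ is continuous on this set and is homotopic to $\phi$ on the $1$-skeleton.

Let $\vartheta(e)$ be the increment of a real lift of $\phi H_t$ along an oriented edge $e$. Then $\wind(\alpha)$ is the sum of $\vartheta$ over the edges of $\alpha$. The diameters of the edges tend to $0$ in $\overline Y$. By uniform continuity, for every $\eps>0$ we have $|\vartheta(e)|\le\eps$ for all but finitely many $e$. Hence $|\wind(\alpha_N)|\le\eps\,\mathrm{length}(\alpha_N)+O_\eps(1)$.
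\end{proof}

\subsection{Construction of the group.}

Let $F$ be the free group on $a,b,u,w$. Let $\varphi$ be its automorphism that fixes $a$ and $b$, sends $u$ to $aua^{-1}$, and sends $w$ to $bwb^{-1}$. For $n\in\mathbb Z$, put
\[
x_n=a^nua^{-n},\qquad y_n=b^nwb^{-n},\qquad e_n=x_n^{-1}y_n,\qquad f_n=y_n^{-1}x_{n+1}.
\]
The automorphism $\varphi$ raises all these indices by $1$. The $x_n$ and $y_n$ freely generate a subgroup, and $x_0$ together with the $e_n$ and $f_n$ is another basis of it. So $K_1=\langle e_n:n\in\mathbb Z\rangle$ and $K_2=\langle f_n:n\in\mathbb Z\rangle$ are free on these generators, and they generate $K=K_1*K_2$. Define
\[
\Gamma_0=\langle F,s_1,s_2\mid s_igs_i^{-1}=\varphi(g)\ \ (g\in F,\ i=1,2)\rangle.
\]
The subgroups $L_i=K_i\rtimes\langle s_i\rangle$ are free, with bases $\{e_0,s_1\}$ and $\{f_0,s_2\}$, and $L_i\cap F=K_i$. Form the HNN extensions
\[
\Gamma_1=\langle\Gamma_0,r_1\mid[r_1,L_1]=1\rangle,\qquad
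\Gamma_2=\langle\Gamma_1,r_2\mid[r_2,L_2]=1\rangle.
\]
Put $t_i=s_ir_i$. Then $t_1^ne_0t_1^{-n}=e_n$ and $t_2^nf_0t_2^{-n}=f_n$.

\begin{lem}
The elements $e_0,f_0,t_1,t_2$ freely generate a subgroup $C$ of $\Gamma_2$.
\end{lem}
\begin{proof}
The free group on these four letters is the HNN extension of $K$ with stable letters $t_i$ acting as $\varphi$ on $K_i$. Take a reduced word in this extension and substitute $t_i=s_ir_i$. Between consecutive letters $r_i^{\pm1}$ and $r_i^{\mp1}$ there stands an element $s_i^jks_i^{j'}$ with $k\in K\setminus K_i$. This element is not in $L_i$. So the word is reduced in $\Gamma_2$, viewed as an HNN extension of $\Gamma_0$ with two stable letters, and Britton's lemma applies.
\end{proof}

Let $\psi$ be the automorphism of $C$ that fixes $t_1$ and $t_2$, sends $e_0$ to $t_1e_0t_1^{-1}$, and sends $f_0$ to $t_2f_0t_2^{-1}$. Our group is
\[
\Gamma=\langle\Gamma_2,z\mid zgz^{-1}=\psi(g)\ \ (g\in C)\rangle.
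\]

We build a classifying space for it. The group $\Gamma_2$ is the amalgam of $\langle F,s_1,r_1\rangle$ and $\langle F,s_2,r_2\rangle$ over $F$. Let $Y_1$ and $Y_2$ be the presentation complexes of these two groups given by their descriptions as iterated HNN extensions. Each contains the rose $B$ of $F$. Put
\[
Y'=Y_1\cup(B\times[1,2])\cup Y_2,
\]
based at the vertex of $Y_1$. Let $\gamma$ be the edge from $Y_1$ to $Y_2$. Represent $e_0$ and $t_1$ by loops in $Y_1$, and represent $f_0$ and $t_2$ by conjugates under $\gamma$ of loops in $Y_2$. Let $Y$ be obtained from $Y'$ by adding an edge $z$ and four $2$-cells realising $\psi$.

At each stage we have formed a graph of aspherical spaces whose edge spaces are finite graphs with $\pi_1$-injective attaching maps. So $Y$ is a finite aspherical $2$-complex with fundamental group $\Gamma$.

\subsection{Short loops with large winding number.}

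Let $\widetilde Y'\subset\widetilde Y$ be the copy of the universal cover of $Y'$ through the base point. It contains $\widetilde B\times[1,2]$, where $\widetilde B$ is the Cayley tree of $F$. Let $\square$ be the square over the edge $[1,a]$ of $\widetilde B$.

Define a $1$-cochain $\chi$ on $\widetilde Y'$ as follows. It takes the value $1$ on the edge $\{g\}\times[1,2]$ when the reduced word $g\in F$ begins with the letter $a$, and it vanishes on all other edges. Up to sign, its coboundary is the indicator of $\square$. So $|\wind(\alpha)|=|\chi(\alpha)|$ for every edge loop $\alpha$ in $\widetilde Y'$.

\begin{lem}\label{loops}
The word
\[
(ze_0f_0)^Nz^{-N}a^{N+1}u^{-1}a^{-N}ua^{-1},
\]
read from the vertex $(x_1,1)$, is a loop $\alpha_N$ with $|\wind(\alpha_N)|=N$.
\end{lem}
\begin{proof}
Using only the relations that involve $z$, we can rewrite $(ze_0f_0)^Nz^{-N}$ as
\[
\prod_{n=1}^N z^ne_0f_0z^{-n}=\prod_{n=1}^N(t_1^ne_0t_1^{-n})(t_2^nf_0t_2^{-n}).
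\]
The cells used are not $\square$, so this rewriting does not change the winding number. The new path lies in $\widetilde Y'$ and passes successively through $x_1,y_1,x_2,y_2,\dots,x_{N+1}$ in $\widetilde B\times\{1\}$. The rest of the word equals $x_{N+1}^{-1}x_1$, so it closes the loop inside $\widetilde B\times\{1\}$.

The subpath from $x_n$ to $y_n$ projects into $Y_1$ and contributes nothing to $\chi$. Up to backtracking, the subpath from $y_n$ to $x_{n+1}$ crosses $\{y_n\}\times[1,2]$, travels over $Y_2$, and returns along $\{x_{n+1}\}\times[1,2]$. The word $y_n$ begins with $b$ and the word $x_{n+1}$ begins with $a$, so this subpath contributes $-1$. The total is $-N$.
\end{proof}

\begin{proof}[Proof of \ref{counter}]
The loop $\alpha_N$ has length $O(N)$. It is a concatenation of a bounded number of powers of fixed loops in $Y$, each representing an element of infinite order. As $\Gamma$ acts freely on the edges of $\widetilde Y$, the loop $\alpha_N$ crosses each edge a uniformly bounded number of times. By Lemmas \ref{winding} and \ref{loops}, $\Gamma$ admits no $\cZ$-structure.

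The group $\Gamma_0$ admits an $E\cZ$-structure by Corollary \ref{hyp}. Each of $\Gamma_1$, $\Gamma_2$ and $\Gamma$ is an HNN extension of the preceding group over finitely generated free subgroups. The first of these three groups without a $\cZ$-structure, and the first without an $E\cZ$-structure, give the remaining assertions.
\end{proof}

\end{document}
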